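\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\Vn}{V^\natural}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{Uniqueness of the Self-Dual Integral Form\\ of the Moonshine Module}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

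\begin{abstract}
We show that the moonshine vertex operator algebra contains exactly one self-dual integral form, with no assumption of symmetry. This form is generated by its weight 2 subspace, and its automorphism group scheme is the constant group scheme given by the monster. More generally, the self-dual forms over any integral domain are classified by torsors under the monster.

\medskip\noindent
\emph{Key words:} moonshine; vertex operator algebra; integral form; automorphism group scheme
\end{abstract}

\tableofcontents

\section{Introduction}

In this paper, we classify the self-dual forms of the moonshine module $\Vn$ over all integral domains. Over $\bZ$, we find that the form $\Vn_\bZ$ constructed by Carnahan \cite{C19} is the only one. In fact, any integral form in $\Vn$ whose weight 2 lattice is unimodular is equal to $\Vn_\bZ$ (Theorem~\ref{thm:main}). Monster symmetry is therefore a consequence of self-duality. Along the way, we show that $\Vn_\bZ$ is generated over $\bZ$ by its weight 2 lattice (Theorem~\ref{thm:generation}), and that its automorphism group scheme is the constant group $\bM$ (Theorem~\ref{thm:aut}). In particular, the monster is the full automorphism group of the moonshine module over every field.

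Frenkel, Lepowsky, and Meurman \cite{FLM88} constructed $\Vn$ together with a rational form. They proved that in characteristic zero it is generated in weight 2, and they identified its automorphism group using Tits's theorem on the Griess algebra \cite{T84}. For their work on modular moonshine, Borcherds and Ryba \cite{BR96} obtained a self-dual form over $\bZ[1/2]$, and asked for one over $\bZ$. Dong and Griess \cite{DG12} found $\bM$-invariant integral forms, without control of their determinants. The main theorem of \cite{C19} gives a form that is both self-dual and $\bM$-invariant. That theorem includes a uniqueness statement, but only among forms whose base changes to certain cyclotomic rings are prescribed in advance. It does not exclude other self-dual forms, even with monster symmetry, and it does not determine the automorphism group after reduction modulo a prime.

Since then, $\Vn_\bZ$ has been applied to moonshine for integral group rings \cite{CU21}, and the automorphism functor of a finitely generated vertex algebra over a ring has been shown to be representable under mild hypotheses \cite{CK25,GMP26}. The closest result to our Theorem~\ref{thm:aut} is due to Carnahan and Kobayashi \cite{CK25}, who determine the automorphism group schemes of lattice vertex algebras. Their method rests on the weight 1 Lie algebra, which vanishes for $\Vn$. The closest classification result that we know is Simon's determination of the maximal invariant forms of the weight 2 algebras generated by two Ising vectors, described in \cite{G19}.

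Our argument has four ingredients:
\begin{enumerate}\itemsep=0pt
\item A decomposition of $\Vn$ under elementary abelian groups whose non-identity elements all lie in class 2B or all lie in class 3B. This reduces questions about $\Vn$ to questions about the Leech lattice. The idea comes from \cite{BR96,C19}, where groups of rank 2 are used. We also need rank 3.
\item Calculations with minimal vectors, showing that the relevant fixed-point subalgebras of the Leech lattice vertex operator algebra are generated in weight 2 and have almost no derivations.
\item Kempf's theorem on optimal one-parameter subgroups \cite{K78}. We use it to show that the weight 2 structure is stable, in the sense of geometric invariant theory, in every characteristic. The principle that a model with stable reduction is unique is well known; see \cite{K97} for hypersurfaces.
\item The minimal degrees of modular representations of $\bM$ \cite{GS94}, and the classification of finite simple groups, which we invoke in Lemma~\ref{lem:overgroups}.
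\end{enumerate}
The first two ingredients also lead to an explicit construction of $\Vn_\bZ$, which we include.

All of the forms we classify become isomorphic to the moonshine module over some field. Our results do not address the conjecture of \cite{FLM88} on the uniqueness of $\Vn$ over $\bC$.

\section{Fixed-point subalgebras for the Leech lattice}

We use the definitions of \cite[Section 2.2]{C19}. The weight spaces of a vertex operator algebra $V$ over a commutative ring $R$ are finite projective, and homomorphisms preserve the grading and the conformal vector $\omega$. An invariant bilinear form is one for which the adjoint of $u_n$, for $u$ of weight $m$, is
\[ u_n^* = (-1)^m \sum_{i\ge0}\big(L_1^{(i)}u\big)_{2m-i-n-2}, \]
where the $L_1^{(i)}$ are divided powers of $L_1$. We call $V$ self-dual if it has such divided powers and an invariant form that is perfect on each weight space. Suppose $V_0=R\unit$ and $V_1=0$. Then we normalize the form by $(\unit,\unit)=1$, and $V_2$ is a commutative algebra under $uv=u_1v$, satisfying
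\[ (u,v)\unit=u_3v, \qquad \omega v=2v, \qquad (uv,\omega)=2(u,v). \]

Throughout, $\ell$ is 2 or 3, $\zeta$ is a primitive $\ell$-th root of unity, and
\[ R_2=\bZ[1/2], \qquad R_3=\bZ_{(2)}[\zeta]. \]
The letter $k$ denotes an algebraically closed field of characteristic $p\ge0$. When we work over $k$, we take $\ell=3$ if $p=2$, and $\ell=2$ otherwise, so that $k$ is an $R_\ell$-algebra.

\subsection{Minimal vectors}

Let $\Lambda$ be the Leech lattice. We need the following facts from \cite[Chapters 10 and 14]{CS99}. The minimal vectors have norm 4, they generate $\Lambda$, and their inner products lie in $\{0,\pm1,\pm2,\pm4\}$. If $\alpha$, $\delta$ are minimal and $(\alpha,\delta)=2$, then among the 4600 minimal vectors $\beta$ with $(\alpha,\beta)=2$, there are 891 with $(\beta,\delta)=2$ and 2816 with $(\beta,\delta)=1$.

Let $\sigma$ be a fixed-point free isometry of $\Lambda$ of order $\ell$. Its centralizer, which is $Co_0$ or $6.Suz$, is transitive on minimal vectors \cite{CS99,W83}. Set $\Gamma=\Lambda/(1-\sigma)\Lambda$, an elementary abelian $\ell$-group, and write $[\lambda]$ for the class of $\lambda$.

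\begin{defn}
A proper decomposition of a minimal vector $\alpha$ is an expression $\alpha=\beta+\beta'$, where $\beta$ and $\beta'$ are minimal and linearly independent over the field $\bQ[\sigma]$.
\end{defn}

\begin{lem}\label{lem:leech}
Let $\alpha$ and $\gamma$ be minimal vectors.
\begin{enumerate}\itemsep=0pt
\item We have $[\alpha]\ne0$, and $[\alpha]=[\gamma]$ only if $\gamma\in\langle\sigma\rangle\alpha$. If $\alpha-\gamma\in p\Lambda$, then $\gamma=\pm\alpha$.
\item If $(\alpha,\gamma)=-1$, then $(\alpha,\sigma^j\gamma)\ge-1$ for all $j$.
\item If $\alpha=\beta+\beta'$ is proper, then $(\sigma^j\beta,\beta')\ge0$ for $0<j<\ell$.
\item If $(\alpha,\gamma)=2$ and $i\in\{1,2\}$, then there is a proper decomposition $\alpha=\beta+\beta'$ with $(\beta,\gamma)=i$.
\end{enumerate}
\end{lem}
\begin{proof}
We use the relation $\sum_j\sigma^j=0$. It gives some $j$ with $(\alpha,\sigma^j\gamma)\ge0$, so that $\alpha-\sigma^j\gamma$ has norm at most 8. Since $(1-\sigma)\Lambda$ has minimal norm at least 12, the claims about $\Gamma$ follow. The same argument with $-1$ in place of $\sigma$ treats congruences modulo 2, and for odd $p$ the lattice $p\Lambda$ has minimal norm greater than 16.

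The second and third claims are clear for $\ell=2$. For $\ell=3$, the two remaining inner products in the second claim have sum 1, so they are $\{0,1\}$ or $\{-1,2\}$. In the third claim they have sum 2, and neither is 4, so both are non-negative.

Finally, each minimal $\beta$ with $(\alpha,\beta)=2$ gives a decomposition $\alpha=\beta+(\alpha-\beta)$. It is proper unless $\beta=t\alpha$ for some $t\in\bQ[\sigma]$ with absolute value 1 and real part $1/2$. This excludes at most two vectors.
\end{proof}

We will also use a sublattice. Let $(\pi,d)=(2,24)$ if $\ell=2$, and $(\pi,d)=(\sqrt{-3},12)$ if $\ell=3$. The usual coordinates for the real or complex Leech lattice \cite{CS99,W83} embed a rescaled copy of $\Lambda$ in $\bZ[\zeta]^d$, with $\sigma$ acting as $\zeta$. The vectors whose coordinates are divisible by $\pi$ form the sublattice
\[ \Lambda'=\Big\{\pi y \;\Big|\; y\in\bZ[\zeta]^d,\ (y\bmod\pi)\in\mathcal G,\ \sum y_i\equiv0 \bmod{\pi^2}\Big\}, \]
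where $\mathcal G$ is the extended binary or ternary Golay code, containing the all-ones word. This sublattice has index $\ell$ and contains $(1-\sigma)\Lambda$. Let $f_i$ be $\pi^2$ times the $i$-th coordinate vector. The vectors $\sigma^af_i-\sigma^bf_j$ with $i\neq j$ are minimal, and they generate the kernel of $\Lambda'\to\mathcal G$. The words of minimal weight span $\mathcal G$, and each lifts to a minimal vector $\pi y$ in which the nonzero $y_i$ are suitable units. Thus, $\Lambda'$ is also generated by minimal vectors.

\begin{lem}\label{lem:quadratic}
Let $F$ be a field that is an $R_\ell$-algebra, and let $Q$ be a $\sigma$-invariant quadratic form on $\Lambda\otimes F$ that vanishes on the minimal vectors of $\Lambda'$. If $F$ has characteristic $2$, then $Q$ is a multiple of the reduction of $\lambda\mapsto(\lambda,\lambda)/2$. Otherwise, $Q=0$.
\end{lem}
\begin{proof}
The vectors $\sigma^af_i$ span $\Lambda\otimes\bZ[1/\ell]$. Let $b$ be the polar form of $Q$. For $i\ne j$, we have $Q(f_i)+Q(f_j)=b(f_i,\sigma^af_j)$ for all $a$, and summing over $a$ shows that both sides vanish. The subspaces $F[\sigma]f_i$ are therefore mutually orthogonal for $b$. By using three distinct indices, we see that $t=Q(f_i)$ is independent of $i$ and satisfies $2t=0$. The restriction of $Q$ to $F[\sigma]f_i$ is determined by $t$, since for $\ell=3$ we have $Q(\sigma f_i)=Q(f_i+\sigma f_i)=t$. Thus, $t$ determines $Q$. In characteristic 2, the form $(\lambda,\lambda)/2$ is a nonzero solution.
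\end{proof}

\subsection{The standard form and its weight 2 subspace}

For $\alpha\in\Lambda$, we set
\[ s_\alpha(z)=\sum_{n\ge0}s_{\alpha,n}z^n=\exp\Big(\sum_{n>0}\frac{\alpha(-n)}nz^n\Big), \]
so $s_{\alpha+\beta}(z)=s_\alpha(z)s_\beta(z)$. The coefficients generate a ring $S$, which is a polynomial ring over $\bZ$ on the $s_{\alpha,n}$ with $n>0$ and $\alpha$ in a basis of $\Lambda$. The standard form $(V_\Lambda)_\bZ=\bigoplus_\lambda Se^\lambda$ is a self-dual vertex operator algebra over $\bZ$; see \cite{DG12} and \cite[Lemma 2.43]{C19}. Its vertex operators satisfy
\begin{equation}\label{eq:vertex}
Y(e^\alpha,z)\prod_{i=1}^rs_{\beta_i}(w_i)\,e^\lambda=\pm z^{(\alpha,\lambda)}\prod_{i=1}^r\Big(1-\frac{w_i}z\Big)^{(\alpha,\beta_i)}\,s_\alpha(z)\prod_{i=1}^rs_{\beta_i}(w_i)\,e^{\lambda+\alpha}.
\end{equation}

We lift $\sigma$ to an element of order $\ell$ in $O(\hat\Lambda)$, also written $\sigma$. For $\ell=2$, we take the central lift used in \cite{FLM88}. The centralizer $C$ of $\sigma$ in $O(\hat\Lambda)$ then surjects to the centralizer of $\sigma$ in $O(\Lambda)$; for $\ell=3$ this holds because the kernel of $O(\hat\Lambda)\to O(\Lambda)$ is a 2-group. For $L\in\{\Lambda,\Lambda'\}$, we define
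\[ A^L=\Big(\bigoplus_{\lambda\in L}Se^\lambda\otimes R_\ell\Big)^\sigma. \]
Because $\ell$ is invertible, $A^L$ is a self-dual vertex operator algebra over $R_\ell$, and its formation commutes with base change. It is graded by $\Gamma$, so the characters of $\Gamma$ act on it. It is spanned by values of the operator $\tau=\sum_{j=0}^{\ell-1}\sigma^j$, which satisfies
\begin{equation}\label{eq:trace}
\tau(u)_n\tau(v)=\sum_{j=0}^{\ell-1}\tau\big((\sigma^ju)_nv\big).
\end{equation}

Let $B=\bigoplus_{\chi\in\Gamma}B_\chi$ be the weight 2 algebra of $A^\Lambda$. We keep the names $S$ and $B$ after base change. Write $x_\alpha=\tau(e^\alpha)$ for minimal $\alpha$, and $a\circ b=a(-1)b(-1)\unit$. We identify an element $u$ of $\Sym^2\Lambda\subset S$ with a quadratic form $Q_u$, by $Q_{a\circ b}(\lambda)=(a,\lambda)(b,\lambda)$. Then $Q_\omega(\lambda)=(\lambda,\lambda)/2$, and $(a\circ b,\omega)=(a,b)$.

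\begin{lem}\label{lem:B}
The component $B_0$ consists of the $\sigma$-invariant quadratic forms. For minimal $\alpha$, the component $B_{[\alpha]}$ has basis $x_\alpha$, and all other components vanish. Furthermore:
\begin{enumerate}\itemsep=0pt
\item $ux_\alpha=Q_u(\alpha)x_\alpha$ for $u\in B_0$, and $(x_\alpha,x_{-\alpha})=\pm\ell$.
\item $x_\alpha x_\gamma=0$ if $(\alpha,\sigma^j\gamma)\ge-1$ for all $j$.
\item $x_\beta x_{\beta'}=\pm x_\alpha$ if $\alpha=\beta+\beta'$ is proper.
\end{enumerate}
\end{lem}
\begin{proof}
The quotient of the weight 2 part of $S$ by $\Sym^2\Lambda$ is identified with $\Lambda$ by $\alpha\mapsto s_{\alpha,2}$, so it has no $\sigma$-fixed vectors. With Lemma~\ref{lem:leech}(1), this gives the components. The first product is given by the action of $a(0)b(0)$. The other formulas follow from \eqref{eq:vertex}, \eqref{eq:trace}, and Lemma~\ref{lem:leech}(3).
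\end{proof}

We now work over $k$. Let $\fh=\Lambda\otimes k$, and let $\fh^\pm$ be the $\zeta^{\pm1}$-eigenspace of $\sigma$. These spaces are dual to each other. They are equal to $\fh$ if $\ell=2$, and totally isotropic of dimension 12 if $\ell=3$. We say that an element of $B_0$ is \emph{null} if it has the form $a\circ b$, with $a\in\fh^+$, $b\in\fh^-$, and $(a,a)=(a,b)=(b,b)=0$.

\begin{lem}\label{lem:separate}
Let $\lambda,\mu\in\Lambda$.
\begin{enumerate}\itemsep=0pt
\item If $u$ is null, then $u_1-Q_u(\lambda)$ is nilpotent on each weight space of $Se^\lambda$.
\item If $Q_u(\lambda)=Q_u(\mu)$ for all null $u$, then $\mu\in\langle\sigma\rangle\lambda+p\Lambda$.
\end{enumerate}
\end{lem}
\begin{proof}
For $u=a\circ b$, we have $u_1=a(0)b(0)+\sum_{n>0}\big(a(-n)b(n)+b(-n)a(n)\big)$. When $u$ is null, all modes of $a$ and $b$ commute. The positive modes are locally nilpotent, so on a given weight space the sum is a finite sum of commuting nilpotent operators.

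For the second claim with $\ell=2$, the product $(a,\lambda-\mu)(a,\lambda+\mu)$ vanishes on the quadric $(a,a)=0$. This quadric is irreducible and spans $\fh$, so $\mu=\pm\lambda$ in $\fh$.

Suppose $\ell=3$, and write $\lambda^\pm$ for the components of $\lambda$ in $\fh^\pm$. Define an endomorphism of $\fh^+$ by $Ta=(a,\lambda)\lambda^+-(a,\mu)\mu^+$. By hypothesis, $(Ta,b)=0$ whenever $b\in\fh^-$ and $(a,b)=0$. Then $T$ preserves every line, so it is scalar. It has rank at most 2, so it vanishes, and $\lambda^-\otimes\lambda^+=\mu^-\otimes\mu^+$. Now, $\fh^+$ and $\fh^-$ are the base changes of $\Lambda/2\Lambda$ along the two embeddings of $\bF_2[\sigma]\cong\bF_4$ into $k$. Thus, $\lambda$ and $\mu$ span the same $\bF_4$-subspace of $\Lambda/2\Lambda$, and $\bF_4^\times=\langle\sigma\rangle$.
\end{proof}

\subsection{Generation in weight 2}

\begin{prop}\label{prop:generation}
For $L\in\{\Lambda,\Lambda'\}$, the vertex algebra $A^L$ is generated over $R_\ell$ by its weight $2$ subspace.
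\end{prop}
\begin{proof}
By Nakayama's lemma in each weight, it suffices to prove this over $k$ when $p>0$. Let $A'$ be the subalgebra generated in weight 2. We must show that $\tau(Se^\lambda)\subset A'$ for all $\lambda\in L$. In this proof, all minimal vectors are taken in $L$. We write $\bar\lambda$ for the image of $\lambda$ in $L/pL=\Lambda/p\Lambda$, which has dimension at least 12 over the field $F=\bF_p[\sigma]$.

For a finite sequence $\vec\beta$ of minimal vectors, let $S(\vec\beta)$ be the span of the coefficients of $\prod_is_{\beta_i}(w_i)$. The union of these spaces is a subring of $S$ that contains the coefficients of $s_\lambda(z)$ for all $\lambda\in L$. It is all of $S$, because $\ell\Lambda\subset L$ and we may extract $\ell$-th roots of power series with constant term 1. The scalar factor on the right of \eqref{eq:vertex} is a unit in $k((z))[[w_1,\dots,w_r]]$, so removing it does not change which linear functionals annihilate all coefficients. Hence,
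\begin{equation}\label{eq:span}
\sum_{n\in\bZ} e^\alpha_n\big(S(\vec\beta)e^\lambda\big)=S(\alpha,\vec\beta)e^{\lambda+\alpha}.
\end{equation}

We form a graph on $L\setminus pL$ by joining $\lambda$ to $\lambda+\alpha$ whenever $\alpha$ is minimal and $\bar\lambda$, $\bar\alpha$ are independent over $F$. We claim that for each such edge,
\begin{equation}\label{eq:step}
\tau\big(S(\vec\beta)e^\lambda\big)\subset A' \quad\text{implies}\quad \tau\big(S(\alpha,\vec\beta)e^{\lambda+\alpha}\big)\subset A'.
\end{equation}
Let $v\in S(\vec\beta)e^\lambda$ be homogeneous. By \eqref{eq:trace}, $A'$ contains $\sum_jv^j$, where $v^j=\tau((\sigma^je^\alpha)_nv)$. By independence, the vectors $\bar\lambda+\sigma^j\bar\alpha$ lie in distinct $\sigma$-orbits. Lemma~\ref{lem:separate} shows that each $v^j$ lies in a generalized eigenspace of $u_1$ for every null $u$, and that for each $j\ne0$, some null $u$ gives different eigenvalues to $v^0$ and $v^j$. On a weight space, the projections to generalized eigenspaces are polynomials in $u_1$, so they preserve $A'$. Thus $v^0\in A'$, and \eqref{eq:step} follows from \eqref{eq:span}.

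Next, we show that the graph is connected. Any two vertices are linked by a sequence in $L$ with minimal differences, and no two consecutive terms lie in $pL$. It therefore suffices to make two kinds of detour.
\begin{enumerate}\itemsep=0pt
\item Suppose $\lambda$ and $\lambda+\alpha$ are vertices and $\bar\lambda\in F\bar\alpha$. Choose a minimal $\gamma$ with $\bar\gamma\notin F\bar\alpha$. Then $\lambda$, $\lambda+\gamma$, $\lambda+\alpha+\gamma$, $\lambda+\alpha$ is a path.
\item Suppose $\nu\in pL$ and $\alpha$, $\beta$ are minimal. Choose a minimal $\gamma$ with $\bar\gamma\notin F\bar\alpha+F\bar\beta$. Then $\nu+\alpha$, $\nu+\alpha+\gamma$, $\nu+\gamma$, $\nu+\beta+\gamma$, $\nu+\beta$ is a path.
\end{enumerate}

Fix a minimal vector $\alpha$, so $\tau(e^\alpha)\in A'$. Every minimal vector occurs as the step along some edge. Thus, given a vertex $\lambda$ and a sequence $\vec\beta$, there is a walk from $\alpha$ to $\lambda$ whose steps include all terms of $\vec\beta$, with multiplicity. By \eqref{eq:step}, we get $\tau(Se^\lambda)\subset A'$ for all $\lambda\notin pL$.

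Finally, let $\lambda\in pL$ and $v\in Se^{\lambda-\alpha}$. Then $\tau(v)\in A'$, so again $\sum_jv^j\in A'$. For $j\ne0$, we have $\lambda+(\sigma^j-1)\alpha\notin pL$, so $v^j\in A'$. Hence $v^0\in A'$, and \eqref{eq:span} gives $\tau(Se^\lambda)\subset A'$.
\end{proof}

\subsection{Derivations}

We continue to work over $k$. Set $J=k\omega$ if $p=2$, and $J=0$ otherwise. By Lemma~\ref{lem:quadratic}, an element of $B_0$ that annihilates all $x_\alpha$ lies in $J$.

\begin{prop}\label{prop:derB}
Every derivation $D$ of the $k$-algebra $B$ has image in $J$.
\end{prop}
\begin{proof}
We may assume $D$ is homogeneous of degree $\chi\in\Gamma$. It suffices to show that $Dx_\alpha=0$ for all $\alpha$. Indeed, for $u\in B_0$, the element $Du\in B_\chi$ then annihilates all $x_\alpha$. If $\chi=0$, this gives $Du\in J$. If $\chi\ne0$, it gives $Du=0$, because a proper decomposition $\gamma=\beta+\beta'$ yields $x_\gamma x_{-\beta}=\pm x_{\beta'}\ne0$.

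Suppose $\chi=0$. Then $Dx_\alpha=c(\alpha)x_\alpha$, where $c$ is $\sigma$-invariant and additive on proper decompositions. If $\alpha=\beta+\beta'$ is proper, then so are $\beta=\alpha+(-\beta')$ and $-\beta'=\beta+(-\alpha)$. Adding the relations for the last two gives $c(-\alpha)=-c(\alpha)$. When $\ell=2$, this forces $c=0$. When $\ell=3$, let $\delta=-\sigma\alpha$, so $(\alpha,\delta)=2$ and $\alpha-\delta=-\sigma^2\alpha$. By Lemma~\ref{lem:leech}(4), there is a minimal $\beta\notin\bQ[\sigma]\alpha$ with $(\alpha,\beta)=(\delta,\beta)=2$. The decompositions
\[ \alpha=\beta+(\alpha-\beta),\qquad \delta=\beta+(\delta-\beta),\qquad \alpha-\delta=(\alpha-\beta)+(\beta-\delta) \]
are proper, so $c(\alpha-\delta)=c(\alpha)-c(\delta)$. This says $-c(\alpha)=2c(\alpha)$, so $c=0$.

Suppose $\chi\ne0$. We call a minimal vector $\alpha$ \emph{good} if $(\alpha,\gamma)\ge-1$ for all minimal $\gamma$ in the class $\chi$, a condition that may be vacuous. If $\alpha$ is good, then $B_\chi x_\alpha=0$. Also $\chi\ne\pm[\alpha]$, since $(\alpha,\sigma\alpha)$ and $(\alpha,-\alpha)$ are at most $-2$. If $Dx_\alpha$ were nonzero, it would therefore be a multiple of some $x_\beta$ with $[\beta]=[\alpha]+\chi$. Applying $D$ to $ux_\alpha=Q_u(\alpha)x_\alpha$ gives $Q_u(\beta)=Q_u(\alpha)$ for all $u\in B_0$. By Lemmas~\ref{lem:separate} and~\ref{lem:leech}(1), we have $\beta\in\pm\langle\sigma\rangle\alpha$, so $\chi$ is $0$ or $-2[\alpha]$. Since $-2[\alpha]$ is $0$ or $[\alpha]$, this is a contradiction. Thus, $Dx_\alpha=0$ for good $\alpha$.

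If $\alpha$ is not good, then there is a minimal $\gamma$ in the class $\chi$ with $(\alpha,\gamma)\in\{-2,-4\}$. In the first case, Lemma~\ref{lem:leech}(4), applied to $-\gamma$, gives a proper decomposition $\alpha=\beta+\beta'$ with $(\beta,\gamma)=(\beta',\gamma)=-1$. Both summands are good by Lemma~\ref{lem:leech}(2), so $Dx_\alpha=0$. In the second case, $\alpha=-\gamma$. The summands of any proper decomposition of $\alpha$ lie outside $\bQ[\sigma]\gamma$, so they fall under the cases already treated.
\end{proof}

\subsection{Invariance of the standard form}

\begin{prop}\label{prop:invariance}
Let $L\in\{\Lambda,\Lambda'\}$ and $K=\bQ(\zeta)$. Let $G$ be a finite group of $K$-semilinear automorphisms of $A^L\otimes K$. Suppose $G$ contains the automorphisms given by the characters of $\Gamma$ and by a lift of $-1$ to $C$. Then $G$ preserves $A^L$.
\end{prop}
\begin{proof}
By Proposition~\ref{prop:generation}, it suffices to treat weight 2, and we may do so after completing at a prime $p$ of $R_\ell$. Let $\|\cdot\|$ be the norm on $A^L_2\otimes K_p$ defined by the lattice $A^L_2$. We will show that it is $G$-invariant.

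The ultrametric norms on this vector space form the extended Bruhat--Tits building of its general linear group \cite{BT84}. Any two norms have a common orthogonal basis $\{e_i\}$, and the coordinates $\log\nu(e_i)$ vary linearly along the geodesic between them. A finite group of isometries that preserves a nonempty closed convex subset has a fixed point in that subset \cite[Section 3.2]{BT72}.

Let $\Delta_L(v)$ be the determinant of $v_1$ on the weight 3 subspace. We call a norm $\nu$ admissible if the product, the bilinear form, and the homogeneous polynomial $\Delta_L$ have induced norm at most 1, and $\prod_i\nu(e_i)^2=|\det((e_i,e_j))|$ for a $\nu$-orthogonal basis. These conditions are linear inequalities and a linear equation in the $\log\nu(e_i)$. Thus, the admissible norms form a closed convex $G$-stable set. It contains $\|\cdot\|$ because $A^L$ is self-dual, so it contains a $G$-invariant norm $\nu$.

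The projections to $\Gamma$-homogeneous components are $R_\ell$-linear combinations of elements of $G$, so these components are orthogonal for both norms. We claim that $\nu\ge\|\cdot\|$ on each of them. For minimal $\alpha\in L$, we have
\[ 1=|(x_\alpha,x_{-\alpha})|\le\nu(x_\alpha)\nu(x_{-\alpha})=\nu(x_\alpha)^2. \]
Now let $u$ have degree 0, with $\|u\|=1$. By Lemma~\ref{lem:quadratic}, either some eigenvalue $Q_u(\alpha)$ with $\alpha\in\Lambda'$ minimal is a unit, or $p=2$ and $u$ reduces to a nonzero multiple of $\omega$. In the second case $\Delta_L(u)$ is a unit, since $\omega_1$ acts as 3 in weight 3. In both cases, admissibility gives $\nu(u)\ge1$.

We therefore have $\nu\ge\|\cdot\|$ everywhere. The determinant condition, applied to a common orthogonal basis, forces equality.
\end{proof}

\section{Self-dual forms of the monster vertex operator algebra}

\subsection{Construction and generators}

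We collect the known facts in characteristic zero that we need.

\begin{thm}\label{thm:known}
Let $\ell\in\{2,3\}$, and let $g\in\bM$ lie in class $\ell$B.
\begin{enumerate}\itemsep=0pt
\item We have $\Aut\Vn=\bM$, $\Vn_0=\bC\unit$, $\Vn_1=0$, $\dim\Vn_2=196884$, and $(\omega,\omega)=12$. There is an $\bM$-invariant rational form $\Vn_\bQ$.
\item There is an isomorphism $(\Vn)^g\cong V_\Lambda^\sigma$ of vertex operator algebras over $\bC$. Under this isomorphism, each character of $\Gamma$ and each element of $C$ acts as the restriction of an element of $C_\bM(g)$.
\item The pointwise stabilizer $H$ of $V_{\Lambda'}^\sigma$ in $\bM$ is elementary abelian of order $\ell^2$, and it lies in an elementary abelian group $E$ of order $\ell^3$, such that $N_\bM(H)$ and $N_\bM(E)$ are maximal subgroups inducing $\GL_2(\bF_\ell)$ on $H$ and $\SL_3(\bF_\ell)$ on $E$. Their shapes are
\begin{align*}
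&2^{2+11+22}.(M_{24}\times S_3), && 2^{3+6+12+18}.(L_3(2)\times3S_6) && (\ell=2),\\
&3^{2+5+10}.(M_{11}\times2S_4), && 3^{3+2+6+6}.(L_3(3)\times SD_{16}) && (\ell=3).
\end{align*}
\end{enumerate}
\end{thm}
\begin{proof}
See \cite{FLM88} for the first claim, and \cite{FLM88,CLS18} for the second. For the third, see \cite{ATLAS}, together with \cite{C85} for $\ell=2$ and \cite{W88} for $\ell=3$.
\end{proof}

In particular, all non-identity elements of $E$ lie in class $\ell$B, and $(\Vn)^H=V_{\Lambda'}^\sigma$.

The next theorem is due to Carnahan \cite[Theorem 3.22 and Corollary 3.26]{C19}, and we give a different proof. Our proof avoids a step that we were unable to follow: in \cite[Lemma 3.2]{C19}, two embeddings of $V_\Lambda$ are taken to agree on a fixed-point subalgebra, although their images are non-isomorphic as modules for that subalgebra.

\begin{thm}\label{thm:existence}
There is an $\bM$-invariant self-dual $\bZ$-form $\Vn_\bZ\subset\Vn_\bQ$ such that, for $\ell\in\{2,3\}$, the isomorphism of Theorem~{\rm\ref{thm:known}} identifies $(\Vn_\bZ\otimes R_\ell)^g$ with $A^\Lambda$.
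\end{thm}
\begin{proof}
Fix $\ell$, and let $K=\bQ(\zeta)$ and $\Vn_K=\Vn_\bQ\otimes K$. We first show that $A^\Lambda\subset\Vn_K$. The spaces $B_\chi\otimes\bC$ are simultaneous eigenspaces for elements of $\bM$, with eigenvalues in $K$, so they are spanned by vectors in $\Vn_K$. In particular, $x_\alpha\in c_\alpha\Vn_K$ for a unique $c_\alpha\in\bC^\times/K^\times$. The transitivity of $C$ shows that $c_\alpha$ is independent of $\alpha$, and Lemma~\ref{lem:B}(3) then gives $c_\alpha^2=c_\alpha$. Thus $x_\alpha\in\Vn_K$. If $u\in\Vn_K$ lies in $B_0\otimes\bC$, then all of its eigenvalues $Q_u(\alpha)$ lie in $K$. They determine $u$ by Lemma~\ref{lem:quadratic}, so $u\in B_0\otimes K$, and a dimension count gives $B_0\subset\Vn_K$. The claim now follows from Proposition~\ref{prop:generation}.

By Proposition~\ref{prop:invariance}, $A^\Lambda$ is preserved by $N_\bM(\langle g\rangle)\times\operatorname{Gal}(K/\bQ)$. For $h=mgm^{-1}$, we may therefore define $A(h)=mA^\Lambda$. This is a self-dual $R_\ell$-form of $(\Vn)^h$ that depends only on $\langle h\rangle$. By the same proposition, $A(g)\cap(\Vn)^H=A^{\Lambda'}$ is preserved by $N_\bM(H)$, so it equals $A(h)\cap(\Vn)^H$ for all $h\in H\setminus\{1\}$. Since $N_\bM(E)$ is transitive on the subgroups of order $\ell^2$ in $E$, the forms $A(h)$ and $A(h')$ agree on $(\Vn)^{\langle h,h'\rangle}$ for all $h,h'\in E\setminus\{1\}$.

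For each character $\psi$ of $E$, choose $h\ne1$ in its kernel, and let $A_\psi$ be the $\psi$-eigenspace of $A(h)$. We have just seen that this is independent of $h$. Set $A=\bigoplus_\psi A_\psi$. Because $E$ has rank 3, any two characters vanish on a common element $h\neq1$, so any two summands lie in a common $A(h)$. It follows that $A$ is closed under all products, and that it is a self-dual $R_\ell$-form of $\Vn$ whose $g$-fixed subalgebra is $A^\Lambda$. Moreover,
\begin{equation}\label{eq:sum}
A=\sum_{h\in H\setminus\{1\}}A(h)=\sum_{h\in E\setminus\{1\}}A(h).
\end{equation}
Thus, $A$ is preserved by two distinct maximal subgroups of $\bM$, hence by $\bM$.

For $\ell=2$, this is a $\bZ[1/2]$-form in $\Vn_\bQ$. For $\ell=3$, it is Galois-stable and $R_3$ is unramified over $\bZ_{(2)}$, so it descends to a $\bZ_{(2)}$-form in $\Vn_\bQ$. The intersection of these two forms is a $\bZ$-form that has both of them as localizations, and we take it to be $\Vn_\bZ$.
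\end{proof}

For any commutative ring $R$, we write $\Vn_R=\Vn_\bZ\otimes R$, with weight spaces $\Vn_{R,n}$. Theorem~\ref{thm:main} will show that $\Vn_\bZ$ is the same as the form in \cite{C19}.

\begin{thm}\label{thm:generation}
The vertex algebra $\Vn_\bZ$ is generated over $\bZ$ by $\Vn_{\bZ,2}$.
\end{thm}
\begin{proof}
By \eqref{eq:sum} and Proposition~\ref{prop:generation}, this holds after base change to $R_2\times R_3$, which is faithfully flat over $\bZ$.
\end{proof}

\begin{lem}\label{lem:simple}
For any field $F$, every nonzero graded ideal of $\Vn_F$ contains $\unit$.
\end{lem}
\begin{proof}
Given a nonzero homogeneous $v$ in the ideal, choose $u$ of the same weight with $(u,v)\ne0$. Then $u_{-1}^*v=(u,v)\unit$ lies in the ideal.
\end{proof}

\subsection{The Griess algebra in arbitrary characteristic}

Let $U=\Vn_{k,2}$, and identify $U^g$ with $B$. Let $n(p)=196882$ if $p\in\{2,3\}$, and $n(p)=196883$ otherwise. Every nontrivial representation of $\bM$ over $k$ has dimension at least $n(p)$ \cite{GS94,J05}. Since $\omega\neq0$ and $(\omega,\omega)=12$, the module
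\[ X=\omega^\perp/(\omega^\perp\cap k\omega) \]
has dimension exactly $n(p)$. The characters of $\Gamma$ act nontrivially on it. As $\bM$ is perfect, $X$ has a nontrivial composition factor, so $X$ is irreducible.

Choose $a_1,\dots,a_{12}\in\fh^+$ and $b_1,\dots,b_{12}\in\fh^-$ with $(a_i,a_j)=(b_i,b_j)=0$ and $(a_i,b_j)=\delta_{ij}$. The elements $u_{ij}=a_i\circ b_j$ of $B_0$ are linearly independent, and they satisfy
\begin{equation}\label{eq:matrix}
u_{ij}u_{rs}=\delta_{jr}u_{is}+\delta_{is}u_{rj},\qquad (u_{ij},\omega)=\delta_{ij},\qquad \omega=\sum_iu_{ii}.
\end{equation}

\begin{lem}\label{lem:subalgebra}
Every subalgebra of $U$ of codimension at most $4$ contains $\omega^\perp$.
\end{lem}
\begin{proof}
By \eqref{eq:matrix}, multiplication gives a perfect pairing, with values in $ku_{12}$, between the 10-dimensional spaces spanned by $\{u_{1j}\}_{j\ge3}$ and $\{u_{j2}\}_{j\ge3}$. The subalgebra meets each of them in dimension at least 6, so it contains $u_{12}$. In the same way, it contains all $u_{ij}$ with $i\ne j$. It then contains $u_{ij}u_{ji}=u_{ii}+u_{jj}$, hence $\omega$. The intersection of all such subalgebras is therefore an $\bM$-submodule containing $\omega$ and $u_{12}$. Since $X$ is irreducible, it contains $\omega^\perp$.
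\end{proof}

Define $D_0\colon U\to U$ by $D_0v=(v,\omega)\omega$.

\begin{prop}\label{prop:derU}
If $p\ne2$, then $U$ has no nonzero derivations. If $p=2$, then every derivation of $U$ is a multiple of $D_0$.
\end{prop}
\begin{proof}
The group $E$ acts diagonalizably on the space of derivations, so it suffices to consider an eigenvector $D$. Then $D$ commutes with a subgroup $H'\subset E$ of order $\ell^2$. The subalgebras $U^h$ with $h\in H'\setminus\{1\}$ span $U$, are preserved by $D$, and are $\bM$-conjugate to $B$. By Proposition~\ref{prop:derB}, $D$ has image in $J$. Its kernel is then a subalgebra of codimension at most 1, so it contains $\omega^\perp$.
\end{proof}

When $p=2$, the maps $1+tD_0$ form a one-parameter group of automorphisms of $U$, because $\omega v$, $(uv,\omega)$, and $(\omega,\omega)$ all vanish. To remove them, we use the $\bM$-invariant homogeneous polynomial
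\[ \Delta(v)=\det\big(v_1\colon\Vn_{k,3}\to\Vn_{k,3}\big), \]
which is defined over $\bZ$.

\begin{cor}\label{cor:finite}
The group of algebra automorphisms of $U$ that preserve $\Delta$ is finite.
\end{cor}
\begin{proof}
The dimension of the algebraic group $\Aut U$ is at most that of the space of derivations. This settles the case $p\ne2$, and for $p=2$ it shows that the identity component is $\{1+tD_0\}$. If $(v,\omega)=1$, then $\Delta(v+tD_0v)=\det(v_1+3t)$ is a non-constant polynomial in $t$. Thus, only finitely many elements of the identity component preserve $\Delta$.
\end{proof}

\subsection{The automorphism group scheme}

\begin{lem}\label{lem:rigid}
The vertex operator algebra $\Vn_k$ has no nonzero weight-preserving derivations. An automorphism $h$ of $\Vn_k$ is trivial if $h-1$ has rank at most $2$ on $X$, or if $h$ acts on $X$ by a scalar.
\end{lem}
\begin{proof}
Fix a minimal vector $\alpha$, and choose $a\in\fh^+$ and $b\in\fh^-$ orthogonal to $\alpha$, with $(a,b)=1$. Then $u=a\circ b$ satisfies $D_0u=\omega$ and $u_0x_\alpha=0$. On the other hand, $D_0x_\alpha=0$ and $\omega_0x_\alpha=\tau(\alpha(-1)e^\alpha)\ne0$. If a derivation restricts to $tD_0$ on $U$, or an automorphism restricts to $1+tD_0$, then applying it to $u_0x_\alpha=0$ gives $t=0$. The first claim now follows from Proposition~\ref{prop:derU} and Theorem~\ref{thm:generation}.

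If $h-1$ has rank at most 2 on $X$, then it has rank at most 4 on $U$. By Lemma~\ref{lem:subalgebra}, $h$ fixes $\omega^\perp$ pointwise. Since $h$ is an isometry, $(h-1)U\subset k\omega$. Thus, $h$ restricts to some $1+tD_0$, and so $h=1$.

If $h$ acts on $X$ by a scalar $c$, then $hu_{ij}\in cu_{ij}+k\omega$ for $i\ne j$. Applying $h$ to $u_{12}u_{23}=u_{13}$ and comparing coefficients of $u_{13}$ gives $c^2=c$. Then $c=1$, and the previous case applies.
\end{proof}

\begin{lem}\label{lem:overgroups}
Let $G$ be a finite group with $\bM\subset G\subset\GL(X)$. Suppose no element $h\ne1$ of $G$ is scalar or has $h-1$ of rank at most $2$. Then $G=\bM$.
\end{lem}
\begin{proof}
Write $n=n(p)$. Recall from \cite{ATLAS} that $\bM$ has trivial Schur multiplier and trivial outer automorphism group, and that its smallest character degrees are 1, 196883, and 21296876. Since $196884=108\cdot1823$ does not divide $|\bM|$, it follows that $\bM$ acts trivially on any set with at most $n+2$ elements.

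Let $N$ be a minimal normal subgroup of $G$. The monster preserves each $N$-isotypic component of $X$, so there is only one. Since $G$ has no nontrivial scalars, $N$ is non-abelian, so $N\cong T^r$ for a non-abelian simple group $T$. An irreducible $N$-submodule of $X$ is a tensor product of $r$ nontrivial modules, so $2^r\le n$, and $\bM$ normalizes each factor $T$. Because $\operatorname{Out}(T)$ is solvable, conjugation gives a homomorphism $\bM\to T$. It is nontrivial by Schur's lemma, hence injective. Every nontrivial $T$-module then has dimension at least $n$, so $T$ is irreducible on $X$, and $C_G(T)=1$. We conclude that $r=1$ and
\[ \bM\subset T\subset G\subset\Aut T. \]

If $T$ is sporadic, then $T=\bM$ by comparing orders, and so $G=\bM$. We exclude the other finite simple groups.

If $T$ is the alternating group of degree $m$, then $m>n+2$. However, its nontrivial modules have dimension at least $m-2$ \cite[Proposition 5.3.7]{KL90}.

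Suppose $T$ is of Lie type in characteristic $q$. Projective representations of $\bM$ lift to linear representations, so $T$ has no faithful projective representation of degree less than $n(q)$ in characteristic $q$. This excludes the exceptional types, including the Tits group, since they have such representations of degree at most 248. Thus, $T$ is classical, with natural module of dimension $m\ge n(q)$. If $q\ne p$, then the Landazuri--Seitz bounds \cite[Theorem 5.3.9]{KL90} imply $n\ge2^{m/3}$, which is false. If $q=p$, then $m\geq n$. For $m$ this large, the only nontrivial irreducible projective representation of degree at most $m$ in characteristic $p$ is the natural one, up to automorphisms of $T$ \cite[Proposition 5.4.11]{KL90}. Hence, some element $h\in T$ of order $p$ acts on $X$ as a scalar multiple of a long root element in the natural representation. The scalar is 1, because both operators are unipotent. Then $h-1$ has rank at most 2, contrary to our hypothesis.
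\end{proof}

\begin{thm}\label{thm:aut}
For any commutative ring $R$, the automorphism group of $\Vn_R$ is the group of locally constant functions $\Spec R\to\bM$. That is, the automorphism group scheme of $\Vn_\bZ$ is the constant group scheme $\bM$.
\end{thm}
\begin{proof}
By Theorem~\ref{thm:generation}, $\Aut\Vn_k$ acts faithfully on $U$, so it is finite by Corollary~\ref{cor:finite}. By Lemma~\ref{lem:rigid}, it acts faithfully on $X$ and satisfies the hypotheses of Lemma~\ref{lem:overgroups}. Thus, $\Aut\Vn_k=\bM$.

Let $h\in\Aut\Vn_R$, and let $P$ be a prime ideal of $R$. Over an algebraic closure $k$ of the residue field, $h$ agrees with a unique $m\in\bM$. We must show that $h=m$ near $P$, and we may assume $m=1$. Let $I\subset P$ be the ideal generated by the matrix entries of $h-1$ in weight 2. By Theorem~\ref{thm:generation}, $h$ is trivial modulo $I$ in all weights. Since $I$ is finitely generated, it suffices to show that $I=0$ when $R$ is local with maximal ideal $P$.

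Consider the map $\Vn_\bZ\to\Vn_\bZ\otimes I/PI$ induced by $h-1$. It satisfies the Leibniz rule for all products, because $I^2\subset PI$. Composing it with any $R/P$-linear map $I/PI\to k$ yields a weight-preserving derivation of $\Vn_k$, which vanishes by Lemma~\ref{lem:rigid}. Hence $I=PI$, and Nakayama's lemma gives $I=0$.
\end{proof}

\subsection{Forms over valuation rings}

We use Kempf's theorem in the following form \cite[Theorem 3.4 and Corollary 3.5]{K78}. Let a connected reductive group $G$ over $k$ act linearly on a finite dimensional space, and let $\xi$ be a vector whose orbit is not closed. Then there is a one-parameter subgroup $\rho$ such that $\lim_{t\to0}\rho(t)\xi$ exists and lies outside $G\xi$, and such that the stabilizer of $\xi$ in $G(k)$ lies in the parabolic subgroup
\[ P(\rho)=\big\{h\in G \;\big|\; \lim_{t\to0}\rho(t)h\rho(t)^{-1}\text{ exists}\big\}. \]

\begin{prop}\label{prop:stable}
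Let $\{e_i\}$ be a basis of $U$, with coordinates $y_i$, and let $n_i$ be integers with sum zero. Suppose:
\begin{enumerate}\itemsep=0pt
\item $n_r\ge n_i+n_j$ whenever $e_r$ has nonzero coefficient in $e_ie_j$,
\item $n_i+n_j\le0$ whenever $(e_i,e_j)\ne0$,
\item $\sum m_in_i\le0$ whenever $\prod y_i^{m_i}$ has nonzero coefficient in $\Delta$.
\end{enumerate}
Then all $n_i$ are zero.
\end{prop}
\begin{proof}
Let $\xi$ be the triple consisting of the product, the bilinear form, and $\Delta$, viewed as a vector in a representation of $\SL(U)$. For the one-parameter subgroup given by $\rho(t)e_i=t^{n_i}e_i$, the three conditions say precisely that $\lim_{t\to0}\rho(t)\xi$ exists. This limit is fixed by $\rho$. If the orbit of $\xi$ is closed, then the limit has finite stabilizer by Corollary~\ref{cor:finite}, so $\rho$ is trivial. It therefore suffices to show that the orbit is closed.

Suppose not. The monster is perfect, so it lies in $\SL(U)$, and it fixes $\xi$. Kempf's theorem gives a nontrivial $\rho$ such that the limit exists and $\bM\subset P(\rho)$. The sum $U_+$ of the positive weight spaces of $\rho$ is then a nonzero $\bM$-submodule. By the three conditions for this $\rho$, each element of $U_+$ acts nilpotently on $U$, the space $U_+$ is totally isotropic, and $\Delta$ vanishes on $U_+$.

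Isotropy gives $\dim U_+\le98442<n(p)$, so $\bM$ acts trivially on $U_+$. In particular, $U_+$ is fixed by $g$ and by the characters of $\Gamma$, so $U_+\subset B_0$. Nilpotence gives $Q_u(\alpha)=0$ for all $u\in U_+$ and all minimal $\alpha$. By Lemma~\ref{lem:quadratic}, we have $p=2$ and $U_+=k\omega$. However, $\Delta(\omega)$ is a power of 3, so it is nonzero. This is a contradiction.
\end{proof}

\begin{thm}\label{thm:local}
Let $O$ be a valuation ring with fraction field $K$. Let $W\subset\Vn_K$ be a graded vertex subalgebra over $O$, such that each $W_n$ is the $O$-span of a basis of $\Vn_{K,n}$. If the bilinear form is a perfect $O$-valued pairing on $W_2$, then $W=\Vn_O$.
\end{thm}
\begin{proof}
Let $\kappa$ be the residue field, with algebraic closure $k$. By the elementary divisor theorem for valuation rings, there are a basis $\{e_i\}$ of $\Vn_{O,2}$ and scalars $t_i\in K^\times$ such that $\{t_ie_i\}$ is a basis of $W_2$. Let $\gamma_i$ be the valuation of $t_i^{-1}$. Both Gram determinants are units, so $\sum\gamma_i=0$.

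The product, the form, and $\Delta$ have coefficients in $O$ with respect to both bases. For $\Delta$, this holds because $v_1$ preserves $W_3$ for all $v\in W_2$. If the coefficient of $e_r$ in $e_ie_j$ is a unit, then $t_it_j/t_r\in O$, so $\gamma_r\ge\gamma_i+\gamma_j$. In the same way, the $\gamma_i$ satisfy the other two conditions of Proposition~\ref{prop:stable} for the image of $\{e_i\}$ in $U$.

The $\gamma_i$ generate an ordered free abelian group of finite rank. A finite set of positive elements in this group satisfies no nontrivial linear relation with non-negative rational coefficients. By Gordan's theorem of the alternative, some homomorphism to $\bZ$ is positive on that set. We may therefore choose a homomorphism to $\bZ$ that preserves our finitely many inequalities and the signs of the $\gamma_i$. Proposition~\ref{prop:stable} then shows that all $\gamma_i$ vanish, so $W_2=\Vn_{O,2}$.

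By Theorem~\ref{thm:generation}, we have $\Vn_O\subset W$. The induced map $\Vn_\kappa\to W\otimes_O\kappa$ sends $\unit$ to the vacuum of a nonzero vertex algebra, so it is injective by Lemma~\ref{lem:simple}. It is bijective by comparing dimensions, and Nakayama's lemma gives $W=\Vn_O$.
\end{proof}

\begin{rem}
The use of weight 3 is necessary, because the Griess algebra has a second unimodular integral form with monster symmetry, namely
\[ \{v\in\Vn_{\bZ,2}\mid(v,\omega)\in2\bZ\}+\bZ\,\tfrac\omega2. \]
This lattice is unimodular because $\omega$ is primitive of norm 12, and it is closed under multiplication because $\omega/2$ is the identity and $(uv,\omega)=2(u,v)$. Compare the discussions of Norton's lattice in \cite{C85,BR96}.
\end{rem}

\subsection{Classification of self-dual forms}

\begin{defn}
Let $R$ be an integral domain. An $R$-form of $\Vn$ is a vertex operator algebra $W$ over $R$ such that $W\otimes_R\Omega\cong\Vn_\Omega$ for some field $\Omega$ containing $R$.
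\end{defn}

For such a form, $W_0$ is projective of rank 1 and $\unit$ is nonzero in each fiber, so $W_0=R\unit$. Thus, $u_3v$ defines an $R$-valued pairing on $W_2$. We can now prove our main theorem.

\begin{thm}\label{thm:main}
Let $R$ be an integral domain, and let $W$ be an $R$-form of $\Vn$. The following are equivalent:
\begin{enumerate}\itemsep=0pt
\item $W$ is self-dual.
\item The pairing on $W_2$ is perfect.
\item $W$ is the twist of $\Vn_R$ by a finite \'etale $\bM$-torsor over $\Spec R$.
\end{enumerate}
Twisting is an equivalence from the groupoid of $\bM$-torsors over $\Spec R$ to the groupoid of self-dual $R$-forms of $\Vn$. Furthermore, every $\bZ$-form in $\Vn$ whose weight $2$ lattice is unimodular is equal to $\Vn_\bZ$.
\end{thm}
\begin{proof}
The first condition implies the second. The third implies the first by faithfully flat descent \cite[Propositions 2.23 and 2.28]{C19}. We assume the second, and consider the functor $\mathcal I$ that sends an $R$-algebra $R'$ to the set of isomorphisms $\Vn_{R'}\to W\otimes_RR'$.

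Any homomorphism $\Vn_{R'}\to W\otimes_RR'$ is an isomorphism, since it is injective on fibers by Lemma~\ref{lem:simple} and the weight spaces have equal ranks. By Theorem~\ref{thm:generation}, $\Vn_\bZ$ is spanned by $\unit$ and the iterated products of a basis of $\Vn_{\bZ,2}$. A linear map in weight 2 extends to a homomorphism if and only if it preserves $\omega$ and all $\bZ$-linear relations among these elements. These are polynomial conditions, as in the representability arguments of \cite{CK25,GMP26}. Thus, $\mathcal I=\Spec\mathcal A$ for an $R$-algebra $\mathcal A$ of finite type.

Let $K$ be the fraction field of $R$, with algebraic closure $\bar K$. Since $\mathcal I(\Omega)$ is nonempty, there is some $\phi\in\mathcal I(\bar K)$. For each valuation ring $O$ of $\bar K$ containing $R$, Theorem~\ref{thm:local} gives $\phi^{-1}(W\otimes_RO)=\Vn_O$. The corresponding map $\mathcal A\to\bar K$ therefore takes values in the intersection of these valuation rings, which is the integral closure $\bar R$ of $R$ in $\bar K$. By Theorem~\ref{thm:aut}, we obtain
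\[ \mathcal A\otimes_R\bar R\cong\prod_{m\in\bM}\bar R. \]

The map $\Spec\bar R\to\Spec R$ is surjective, and remains so after base change. This has two consequences. First, all fibers of $\mathcal A$ have dimension $|\bM|$ as vector spaces. Second, the kernel of $\mathcal A\to\mathcal A\otimes_R\bar R$ consists of nilpotent elements. The target is integral over $R$, so $\mathcal A$ is integral over $R$, hence finite. Near any prime of $R$, we can then lift a basis of the fiber to a surjection $R_f^{|\bM|}\to\mathcal A_f$. This map becomes an isomorphism over $K$, so it is injective. Thus, $\mathcal A$ is locally free of rank $|\bM|$.

By Theorem~\ref{thm:aut}, the action map $\mathcal I\times\bM\to\mathcal I\times_R\mathcal I$ is an isomorphism. Hence, $\mathcal I$ is an $\bM$-torsor, and in particular it is finite \'etale. The universal isomorphism over $\mathcal I$ identifies $W$ with the corresponding twist of $\Vn_R$. Conversely, Theorem~\ref{thm:aut} shows that applying this construction to a twist recovers the torsor, so we have an equivalence of groupoids.

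Finally, let $W\subset\Vn$ be a $\bZ$-form with $W_2$ unimodular. By Minkowski's theorem, every finite \'etale cover of $\Spec\bZ$ is split, so there is an isomorphism $\Vn_\bZ\to W$. Its complexification is an automorphism of $\Vn$, hence an element of $\bM$. Since $\bM$ preserves $\Vn_\bZ$, we conclude that $W=\Vn_\bZ$.
\end{proof}

\begin{cor}
Let $R$ be an integral domain. The isomorphism classes of self-dual $R$-forms of $\Vn$ correspond bijectively to conjugacy classes of continuous homomorphisms $\pi_1(\Spec R)\to\bM$, and the automorphism group of a form is the centralizer of the image. In particular, up to isomorphism:
\begin{enumerate}\itemsep=0pt
\item $\Vn_R$ is the only self-dual $R$-form with a faithful monster action.
\item There are exactly $194$ self-dual forms over each finite field, and over each ring $\bZ_p$ of $p$-adic integers.
\item There are finitely many self-dual forms over $\mathcal O_K[1/N]$, for each number field $K$ and each $N\ge1$.
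\end{enumerate}
\end{cor}
\begin{proof}
The correspondence is the usual description of torsors over a connected scheme. The first consequence holds because $\bM$ has trivial center. In the second, the fundamental group is $\hat\bZ$, and $\bM$ has 194 conjugacy classes \cite{ATLAS}. The third follows from Hermite's theorem that $K$ has finitely many extensions of bounded degree that are unramified away from $N$.
\end{proof}

It would be interesting to extend this classification to non-reduced rings. The basic open question is whether every deformation of $\Vn_k$ over an Artin local ring $R$ with residue field $k$ is isomorphic to $\Vn_R$. Theorem~\ref{thm:aut} shows that a trivialization of such a deformation is unique if it exists.

\end{document}
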